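\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CVP}{\mathrm{CVP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{SETH-Hardness of the Closest Vector Problem\\ in Every Non-Euclidean $\ell_p$ Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Closest Vector Problem in the $\ell_p$ norm ($\CVP_p$) asks for the distance from a target point to a lattice of rank $n$. The Strong Exponential Time Hypothesis (SETH) is known to rule out $2^{(1-\delta)n}$-time algorithms whenever $p$ is not an even integer [Bennett et al., FOCS 2017; Aggarwal et al., SODA 2021]. The even norms were left open, and Aggarwal and Kumar [FOCS 2023] gave a barrier against extending the result to them.

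We prove the same lower bound for every even $p\ge4$, by a polynomial time reduction from $k$-SAT on $n$ variables to $\CVP_p$ of rank $n+k-1$. This leaves $p=2$ as the only open case. It also shows that the extra promise in the barrier of Aggarwal and Kumar cannot be removed, unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$.

For $1\le p<2$, we further prove that SETH rules out $2^{(1-\delta)n}$-time approximation of $\CVP_p$ within a constant factor $\gamma(p,\delta)>1$. This was previously known under Gap-SETH.

Both reductions make a few lattice coefficients multiply large integers. By the Chinese Remainder Theorem, one such multiplication acts on many clauses at once.
\end{abstract}

\section{Introduction}

In the \emph{Closest Vector Problem} $\CVP_p$, the input is a basis of a lattice of rank $n$, a target vector and a radius $\rho$. The task is to decide whether some lattice vector is within $\ell_p$ distance $\rho$ of the target. Van Emde Boas \cite{vEB81} showed that the problem is NP-hard. In the Euclidean norm it can be solved in time $2^{n+o(n)}$ \cite{ADS15}. Single-exponential algorithms for other norms were found very recently, and they now cover all $1<p<\infty$ \cite{AM26,Sim26}. Throughout the paper, exponential running times omit factors polynomial in the input length.

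NP-hardness says nothing about the constant in the exponent, although it is constants of this kind that determine the concrete security of lattice-based cryptography. Bennett, Golovnev and Stephens-Davidowitz \cite{BGS17} therefore studied $\CVP_p$ under the Strong Exponential Time Hypothesis (SETH). They ruled out time $2^{(1-\delta)n}$ for odd integers $p$, for $p=\infty$, and for almost all other $p$. Aggarwal, Bennett, Golovnev and Stephens-Davidowitz \cite{ABGS21} extended this to every $p\notin2\Z$. For even $p$, the gadgets behind these results exist only for clauses of width at most $p$. They give reductions from Max-$p$-SAT, but SETH concerns clauses of unbounded constant width. The first open problem of \cite{ABGS21} is thus the following.
\begin{center}
\emph{Does SETH imply that $\CVP_p$ needs time $2^{(1-\delta)n}$ when $p$ is an even integer?}
\end{center}

Aggarwal and Kumar \cite{AK23} gave evidence that no polynomial time reduction can prove this. For any fixed $c$, they showed that such reductions from $k$-SAT to $\CVP_2$ of rank $n^c$, for all $k$, would imply $\mathrm{coNP}\subseteq\mathrm{NP/poly}$. They proved the same for every even $p$ under a promise: the distance to the target is at most $\exp(n^{O(1)})$ times the length of a shortest nonzero lattice vector. They left open whether the promise can be removed.

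We answer the question affirmatively for every even $p$ other than $2$.

\begin{theorem}[Even Norms]\label{thm:main}
Let $p\ge4$ be an even integer and let $k\ge2$. There is a deterministic polynomial time many-one reduction from $k$-SAT on $n$ variables to $\CVP_p$ of rank $n+k-1$. Hence, under SETH, $\CVP_p$ of rank $n$ has no $2^{(1-\delta)n}$-time algorithm for any $\delta>0$.
\end{theorem}

Together with \cite{BGS17,ABGS21}, this gives the lower bound for all $p\in[1,\infty]\setminus\{2\}$. Our method does not apply to $p=2$. The theorem is consistent with \cite{AK23} because our lattices contain extremely short vectors and do not satisfy the promise. In fact the promise is necessary, since the barrier without it would combine with Theorem~\ref{thm:main} to give $\mathrm{coNP}\subseteq\mathrm{NP/poly}$. The barrier is proved by instance compression, and we also obtain the following contrast with $p=2$.

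\begin{corollary}\label{cor:compress}
Let $p\ge4$ be even. Unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$, no polynomial time algorithm maps $\CVP_p$ instances of rank $n$ to equivalent instances, of any problem, with $\poly(n)$ bits.
\end{corollary}

We next turn to $\gamma$-$\CVP_p$, the problem of approximating the distance within a factor $\gamma$. For $p\notin2\Z$, the lower bound of \cite{ABGS21} holds for a constant $\gamma>1$ under the stronger hypothesis Gap-SETH. This too extends to even norms.

\begin{theorem}\label{thm:evenapprox}
Let $p\ge4$ be even and let $\delta>0$. Under SETH there is a constant $c$ such that $(1+n^{-c})$-$\CVP_p$ of rank $n$ has no $2^{(1-\delta)n}$-time algorithm. Under Gap-SETH the same holds for $\gamma$-$\CVP_p$, for some constant $\gamma>1$.
\end{theorem}

It is natural to ask whether a gap hypothesis is needed for constant factors. Building on Bitansky et al.\ \cite{BHIRW24}, Aggarwal, Gupta, Morolia and Zhang \cite{AGMZ26} showed that the Exponential Time Hypothesis suffices for a bound of $2^{\Omega(n)}$, with an unspecified constant in the exponent. For $p<2$ we obtain the full exponent from SETH alone.

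\begin{theorem}[Constant Factors from SETH]\label{thm:gap}
Let $1\le p<2$ and $\delta>0$.\footnote{If $p$ is irrational, we assume that its digits can be computed in polynomial time.} Under SETH there is a constant $\gamma>1$ such that $\gamma$-$\CVP_p$ of rank $n$ has no $2^{(1-\delta)n}$-time algorithm.
\end{theorem}

The factor $\gamma$ cannot be arbitrary, since a large enough constant factor is achievable in time $2^{0.81n}$ \cite{EV22}.

\subsection{Proof Overview}

We view $\CVP_p$ of rank $n$ as the problem of minimizing $\sum_i|a_i(v)|^p$ over $v\in\Z^n$, where the $a_i$ are affine forms.

\paragraph{The earlier framework.} The reductions of \cite{BGS17,ABGS21} use one integer variable for each Boolean variable. For each clause they add an \emph{isolating parallelepiped}, a sum of $p$-th powers that is larger on the falsifying assignment and constant on the others. For even $p$ such a sum is a polynomial of degree $p$, whereas a clause has degree $k$. Auxiliary variables can lower the degree, but even one for each clause would increase the rank too much.

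\paragraph{All clauses in one integer.} Give each clause its own prime. By the Chinese Remainder Theorem, there is a single affine form $s(x)$ whose residue modulo the $i$-th prime is the number of false literals in the $i$-th clause. (Encodings of this type are classical; see, e.g., \cite{MA78}.) The whole formula then becomes one congruence $h(s(x))\equiv\alpha$, where the polynomial $h$ is computed by $k-1$ squarings. It remains to enforce $k-1$ equations of the form $y=\ell^2$, with $y$ a new variable and $\ell$ an affine form in the earlier ones.

\paragraph{Squaring.} We would like to add the penalty $(y-\ell^2)^2$, but it is not convex. We show that $(y-\ell^2)^2+P\ell^2$ is, up to a constant and a small error, a sum of $p$-th powers when $P$ is large. The unwanted term $P\ell^2$ is subtracted from the penalty of the previous squaring, which has a much larger weight and stays convex. The first unwanted term is subtracted from the penalty $\sum_ix_i(x_i-1)$ that makes $x$ Boolean.

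\paragraph{Creating a gap.} To get a constant factor, we pack only a large constant number of clauses into each integer, and we must tolerate a small fraction of wrong multiplications. We protect the multiplications by algebraic geometry codes, whose product property was used to create gaps in \cite{Rub18,BHIRW24}. A low-rate encoding of the assignment would cost too much rank, a difficulty that also arises for short interactive proofs \cite{RR20}. So in each product, the factor that comes from the assignment is placed in a code of rate close to $1$ by guessing its syndrome. Only the other factor gets a low-rate encoding, and it is stored in packed integers. The cost must be almost independent of the size of these integers. This is where we use $p<2$: the second derivative of $|u|^p$ tends to $0$ as $u$ grows.

\subsection{Organization of Paper}
Section~\ref{sec:prelim} contains the definitions and standard facts. Section~\ref{sec:square} gives the squaring gadget. Section~\ref{sec:even} proves the results on even norms, and Section~\ref{sec:gap} proves Theorem~\ref{thm:gap}. Section~\ref{sec:open} lists what remains open.

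\section{Preliminaries}\label{sec:prelim}

\begin{definition}[$\gamma$-$\CVP_p$]
An instance of rank $n$ consists of a rational matrix $\mathbf B$ with $n$ linearly independent columns, a rational vector $\mathbf t$ and a rational $\rho>0$. It is a YES instance if $\min_{v\in\Z^n}\|\mathbf Bv-\mathbf t\|_p\le\rho$, and a NO instance if this minimum exceeds $\gamma\rho$. The case $\gamma=1$ is $\CVP_p$.
\end{definition}

A \emph{$p$-cost} is a function $\Phi(v)=\sum_i|a_i(v)|^p$, given as a list of rational affine forms $a_i$.

\begin{fact}\label{fact:cost}
Each of the following can be done in polynomial time.
\begin{enumerate}
\item Given a $p$-cost $\Phi$ in $n$ variables, find a lattice of rank $n$ and a target whose distance from it is $(\min_{\Z^n}\Phi)^{1/p}$.
\item Do the same when the minimum is restricted to the integer solutions of a system of linear equations and congruences, or report that there are no solutions.
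\item For even $p$, rewrite $\sum_iw_ia_i(v)^p$, with positive rational weights $w_i$, as a $p$-cost.
\end{enumerate}
\end{fact}
\begin{proof}
Write $\Phi(v)=\|\mathbf Bv-\mathbf t\|_p^p$. The columns of $\mathbf B$ generate a lattice of rank at most $n$, and the Hermite normal form gives a basis \cite{KB79}. A direct sum with copies of $\Z$, with target $0$, raises the rank to $n$. For the second item, the Hermite normal form writes a nonempty solution set as $v_0+A\Z^{n'}$ with $n'\le n$, and we substitute this into $\Phi$. For the third, write a weight as $u/b^p$ with positive integers $u,b$. The expansion of $u$ in base $2^p$ expresses it as a sum of $O_p(1+\log u)$ integer $p$-th powers.
\end{proof}

By repeating literals, we assume that each clause of a $k$-CNF has exactly $k$ literals. \emph{SETH} \cite{IP01} states that for every $\delta>0$ there is a $k$ such that $k$-SAT on $n$ variables has no $2^{(1-\delta)n}$-time algorithm. \emph{Gap-SETH} (see \cite{ABGS21}) states that for every $\delta>0$ there are $k$ and $\eta>0$ such that no randomized $2^{(1-\delta)n}$-time algorithm distinguishes satisfiable $k$-CNFs from those in which every assignment violates at least an $\eta$ fraction of the clauses.

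\begin{theorem}[Sparsification \cite{IPZ01,IP01}]\label{thm:sparse}
For all $k$ and $\varepsilon>0$ there is a $\Delta$ such that a $k$-CNF on $n$ variables can be written, in time $2^{\varepsilon n}\poly(n)$, as a disjunction of at most $2^{\varepsilon n}$ $k$-CNFs on the same variables, in each of which every variable occurs in at most $\Delta$ clauses.
\end{theorem}

\section{Squaring with Even Powers}\label{sec:square}

Fix an even $p\ge4$ and put
\[
\kappa:=\frac{\binom p2}{\binom p4}=\frac{12}{(p-2)(p-3)},\qquad \tau:=\frac{p-3}6,\qquad \theta:=2\kappa\tau^2=\frac{2(p-3)}{3(p-2)}<\frac23 .
\]
For an integer $M\ge1$ define
\begin{align*}
E_M(a)&:=\frac{(M+a)^p+(M-a)^p-2M^p}{2\binom p2M^{p-2}},\\
G_M(\ell,y)&:=\frac{\left(M-\frac{\tau y}M+\ell\right)^p+\left(M-\frac{\tau y}M-\ell\right)^p+2\left(M+\frac{\tau y}M\right)^p-4M^p}{2\binom p4M^{p-4}} .
\end{align*}
Up to an additive constant, each is a positive rational combination of $p$-th powers of affine forms. In particular, both are convex.

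\begin{lemma}[Squaring Gadget]\label{lem:square}
For all real $a,\ell,y$ we have $E_M(a)\ge a^2$ and $G_M(\ell,y)\ge0$. Moreover, there is an integer $A$, depending only on $p$, such that for all $B\ge1$ and $|a|,|\ell|,|y|\le B$,
\[
\left|E_M(a)-a^2\right|\le\frac{AB^p}{M^2},\qquad
\left|G_M(\ell,y)-\left(\kappa M^2\ell^2+\ell^4-2y\ell^2+\theta y^2\right)\right|\le\frac{AB^p}{M^2}.
\]
\end{lemma}
\begin{proof}
By the binomial theorem, $E_M(a)-a^2$ is the sum of $\binom pi\binom p2^{-1}a^iM^{2-i}$ over even $i$ with $4\le i\le p$. This proves both claims about $E_M$.

The four numbers raised to the power $p$ in $G_M$, counting the third one twice, have average $M$. So $G_M\ge0$ by convexity. Now put $u=\tau y$. The numerator of $G_M$ equals
\[
2\sum_{i\text{ even}}\binom pi\ell^i\left(M-\frac uM\right)^{p-i}+2\left(M+\frac uM\right)^p-4M^p .
\]
The monomial $\ell^iu^j$ appears only for even $i$ with $i+j\le p$, and it carries the factor $M^{p-i-2j}$. The monomials $1$ and $u$ cancel. The remaining terms with $i+2j\le4$ are
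\[
2\tbinom p2\ell^2M^{p-2}+\left(2\tbinom p4\ell^4-2\tbinom p2(p-2)u\ell^2+4\tbinom p2u^2\right)M^{p-4}.
\]
Divide by $2\binom p4M^{p-4}$. Since $\kappa(p-2)\tau=2$, we get $\kappa M^2\ell^2+\ell^4-2y\ell^2+\theta y^2$. Every other term has $i+2j\ge6$, and so it contributes $O_p(B^p/M^2)$.
\end{proof}

\section{SETH-Hardness of CVP in Even Norms}\label{sec:even}

All of our results on even norms follow from the next theorem.

\begin{theorem}\label{thm:gadget}
Fix an even $p\ge4$ and $k\ge2$. Given a $k$-CNF $\varphi$ with $n$ variables and $m$ clauses, and $\xi\le1/4$ with $1/\xi$ a positive integer, one can compute a $p$-cost $\Phi$ on $\Z^n\times\Z^{k-1}$ and a rational $K$ with the following properties.
\begin{description}
\item[Completeness:] If $x\in\{0,1\}^n$ satisfies $\varphi$, then $\Phi(x,z)\le K+\xi$ for some $z\in\Z^{k-1}$.
\item[Soundness:] At every integer point, $\Phi(x,z)\ge K-\xi$. If $x\in\Z^n$ is not a satisfying Boolean assignment, then $\Phi(x,z)\ge K+1/2$ for all $z\in\Z^{k-1}$.
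\item[Size:] The running time is $\poly(n,m,\log(1/\xi))$, and $K>-\xi$. If $n$ and $m$ are bounded by constants, then $K\le(1/\xi)^{O(1)}$.
\end{description}
\end{theorem}

We prove the theorem in Sections~\ref{sec:def1}--\ref{sec:an1} and draw its consequences in Section~\ref{sec:conseq}.

\subsection{Notations and Definitions}\label{sec:def1}

Let $r:=k-1$.

\begin{lemma}\label{lem:chain}
There are integers $b_1,\dots,b_r$ such that the polynomials $h_0(s):=s$ and $h_j(s):=(2h_{j-1}(s)-b_j)^2$ satisfy $h_r(0)=h_r(1)=\dots=h_r(k-1)<h_r(k)$.
\end{lemma}
\begin{proof}
We maintain that the set $U_j:=h_j(\{0,\dots,k-1\})$ has exactly $k-j$ elements, all smaller than $h_j(k)$. This holds for $j=0$. For $1\le j\le r$, let $u<u'$ be the two smallest elements of $U_{j-1}$, and put $b_j:=u+u'$. The map $t\mapsto(2t-b_j)^2$ takes the same value at $u$ and $u'$, and it is strictly increasing for $t\ge u'$. So the invariant is preserved.
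\end{proof}

Let $\alpha:=h_r(0)$. Let $q_1,\dots,q_m$ be the first $m$ primes greater than $h_r(k)-\alpha$, and let $N$ be their product. Let $e_i\in[0,N)$ be $1$ modulo $q_i$ and $0$ modulo the other primes. Let $s_i(x)$ be the affine form that counts the false literals of the $i$-th clause on Boolean inputs, and put
\[
s(x):=\sum_{i\in[m]}e_is_i(x).
\]
Then $h_r(s(x))\equiv h_r(s_i(x))\pmod{q_i}$. By Lemma~\ref{lem:chain}, for $x\in\{0,1\}^n$,
\begin{equation}\label{eq:crt}
x\text{ satisfies }\varphi\iff h_r(s(x))\equiv\alpha\pmod N .
\end{equation}

Introduce variables $y_1,\dots,y_r$ and the affine forms
\[
\ell_1:=2s(x)-b_1,\qquad \ell_j:=2y_{j-1}-b_j\quad(2\le j\le r),\qquad \ell_{r+1}:=0 .
\]
Call $(x,y)\in\Z^n\times\Z^r$ \emph{correct} if $x$ is Boolean and $y_j=\ell_j^2$ for all $j\in[r]$. Equivalently, $x$ is Boolean and $y_j=h_j(s(x))$ for all $j$.

Since $0\le s(x)\le kmN$ on Boolean inputs, we can compute an integer $B\le(mN)^{O(1)}$ with two properties. First, the absolute values of the coefficients of $\ell_1$, including its constant term, sum to at most $B$. Second,
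\begin{equation}\label{eq:B}
2|h_j(s(x))|+2+\max_i|b_i|\le B\qquad\text{for all }x\in\{0,1\}^n,\ 0\le j\le r .
\end{equation}

\subsection{Construction}

We choose the weights from the last squaring to the first. Set $W_r:=1$ and $P_{r+1}:=0$. For $j=r,r-1,\dots,1$, let $M_j$ be the least power of two such that
\begin{equation}\label{eq:M}
\kappa M_j^2\ge1\qquad\text{and}\qquad W_j\cdot\frac{AB^p}{M_j^2}\le\frac{\xi}{4r},
\end{equation}
and set
\[
P_j:=\kappa M_j^2W_j,\qquad W_{j-1}:=100\,rB^2P_j .
\]
Note that $W_0\ge W_1\ge\dots\ge W_r=1$. Define the quadratic polynomials
\[
R_0(x):=W_0\sum_{i\in[n]}x_i(x_i-1)-P_1\ell_1^2,\qquad
R_j(y_j):=(1-\theta)W_jy_j^2-P_{j+1}\ell_{j+1}^2\quad(j\in[r]),
\]
and the functions
\[
\Psi_0:=R_0,\qquad \Psi_j:=W_jG_{M_j}(\ell_j,y_j)+R_j\quad(j\in[r]),\qquad \Psi:=\sum_{j=0}^r\Psi_j .
\]

We now turn $\Psi$ into a $p$-cost. The quadratic part of $R_0$ is positive definite because $W_0>B^2P_1$. For $j\ge1$, the leading coefficient of $R_j$ is at least $W_j/3-4P_{j+1}>0$. Hence, by completing squares, we can write
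\[
\sum_{j=0}^rR_j=w_0+\sum_{i=1}^{n+r}w_i\,a_i(x,y)^2
\]
with rational affine forms $a_i$ and rationals $w_i$, where $w_i>0$ for $i\ge1$. Let $\widetilde\Psi$ be obtained from $\Psi$ by replacing each $a_i^2$ with $E_M(a_i)$. Here $M$ is large enough that the error bound of Lemma~\ref{lem:square} makes the total change at most $\xi/4$ on $[-B,B]^{n+r}$. This box contains all correct points, so
\begin{equation}\label{eq:tilde}
\widetilde\Psi\ge\Psi\ \text{ everywhere},\qquad \widetilde\Psi\le\Psi+\xi/4\ \text{ at correct points}.
\end{equation}
By Fact~\ref{fact:cost}, there is a rational $K$ such that $\widetilde\Psi+K$ is a $p$-cost. The output is $K$ and
\[
\Phi(x,z):=K+\widetilde\Psi(x,z_1,\dots,z_{r-1},\alpha+Nz_r).
\]

\subsection{Analysis}\label{sec:an1}

We start with a local and a global estimate. If $j\in[r]$ and $|\ell_j|,|y_j|\le B$, then Lemma~\ref{lem:square} and \eqref{eq:M} give
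\begin{equation}\label{eq:local}
\left|\Psi_j-\left(W_j(y_j-\ell_j^2)^2+P_j\ell_j^2-P_{j+1}\ell_{j+1}^2\right)\right|\le\frac\xi{4r}.
\end{equation}
Suppose that $x$ is Boolean and $y_i=\ell_i^2$ for all $i<j$, where $1\le j\le r+1$. Then $\Psi_0=-P_1\ell_1^2$, and \eqref{eq:B} allows us to apply \eqref{eq:local} for $1\le i<j$. The sum telescopes:
\begin{equation}\label{eq:prefix}
\Big|\sum_{i<j}\Psi_i+P_j\ell_j^2\Big|\le\frac\xi4 .
\end{equation}
Taking $j=r+1$ and using \eqref{eq:tilde}, we get
\begin{equation}\label{eq:correct}
-\xi/4\le\widetilde\Psi\le\xi/2\qquad\text{at correct points}.
\end{equation}

For the global estimate, recall that $G_M\ge0$ and note that $\ell_{i+1}^2\le8y_i^2+2B^2$. So at every point, for $i\in[r]$,
\[
\Psi_i\ge\left(W_i/3-8P_{i+1}\right)y_i^2-2B^2P_{i+1}\ge-\frac{W_i}{50r}.
\]
Since the weights are nonincreasing,
\begin{equation}\label{eq:suffix}
\sum_{i>j}\Psi_i\ge-W_j/50\qquad\text{everywhere, for all }0\le j\le r .
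\end{equation}

\paragraph{Parameters of the reduction.} The numbers $N$ and $B$ have $O(m\log(2m))$ bits. We have $W_{j-1}=O(W_j^2B^{p+2}/\xi)$, and $r$ is a constant, so all weights have polynomial bit length. Completing squares is Gaussian elimination. Thus the $w_i$, the $a_i$ and $M$ also have polynomial bit length, and the construction takes polynomial time. If $n$ and $m$ are bounded, all these numbers and $K$ have $O(\log(1/\xi))$ bits, so $K\le(1/\xi)^{O(1)}$. Finally, $\widetilde\Psi+K\ge0$, and so \eqref{eq:correct} gives $K\ge-\xi/2$.

\paragraph{Completeness.} Let $x$ satisfy $\varphi$, and let $(x,y)$ be the correct point that extends it. By \eqref{eq:crt}, $y_r=\alpha+Nz_r$ for an integer $z_r$. Taking $z_j=y_j$ for $j<r$, we get $\Phi(x,z)\le K+\xi$ from \eqref{eq:correct}.

\paragraph{Soundness.} The main step is the following claim.

\begin{claim}\label{claim:wrong}
If $(x,y)\in\Z^n\times\Z^r$ is not correct, then $\Psi(x,y)\ge3/4$.
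\end{claim}
\begin{proof}
Suppose first that $x$ is not Boolean. Put $\mu:=\sum_ix_i(x_i-1)$, so $\mu\ge2$. Every integer $t\notin\{0,1\}$ satisfies $t(t-1)\ge t^2/2$. Hence $\max(1,\|x\|_\infty)^2\le2\mu$, and so $\ell_1^2\le2B^2\mu$. Therefore $\Psi_0\ge(W_0-2B^2P_1)\mu\ge1.96\,W_0$. By \eqref{eq:suffix}, $\Psi\ge W_0\ge1$.

Now let $x$ be Boolean, and let $j$ be the first index with $y_j\ne\ell_j^2$. Fix $x,y_1,\dots,y_{j-1}$. This fixes $y^*:=\ell_j^2=h_j(s(x))$. Consider $g:=\Psi_j-P_j\ell_j^2$ as a function of a real variable $y_j$. It is convex, because $G_{M_j}$ and $R_j$ are convex. If $|y_j-y^*|\le1$, then $|\ell_j|,|y_j|,|\ell_{j+1}|\le B$ by \eqref{eq:B}, and \eqref{eq:local} gives
\[
\left|g(y_j)-W_j(y_j-y^*)^2\right|\le P_{j+1}B^2+\frac\xi{4r}\le\frac{W_j}{100}+\frac1{16}\le\frac{W_j}{10}.
\]
Thus $g(y^*)\le0.1\,W_j$ and $g(y^*\pm1)\ge0.9\,W_j$. By convexity, $g(y_j)\ge0.9\,W_j$ whenever $|y_j-y^*|\ge1$, which includes the given integer $y_j$. Adding \eqref{eq:prefix} and \eqref{eq:suffix},
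\[
\Psi\ge-\frac\xi4+0.9\,W_j-\frac{W_j}{50}\ge\frac34.\qedhere
\]
\end{proof}

Let $(x,z)$ be an integer point and let $y=(z_1,\dots,z_{r-1},\alpha+Nz_r)$. If $(x,y)$ is correct, then $\Phi(x,z)\ge K-\xi$ by \eqref{eq:correct}, and $x$ satisfies $\varphi$ by \eqref{eq:crt}. Otherwise $\Phi(x,z)\ge K+3/4$, by Claim~\ref{claim:wrong} and \eqref{eq:tilde}. This proves Theorem~\ref{thm:gadget}.

\subsection{Consequences}\label{sec:conseq}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:gadget} with $\xi=1/4$, and compute a rational $\rho$ with $K+1/4\le\rho^p<K+1/2$. By Fact~\ref{fact:cost} we get an instance of rank $n+k-1$ and radius $\rho$. It is a YES instance exactly when $\varphi$ is satisfiable. A $2^{(1-\delta)n}$-time algorithm for $\CVP_p$ would therefore solve $k$-SAT in time $2^{(1-\delta)n}\poly(n)$ for every $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compress}]
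Dell and van Melkebeek \cite{DvM14} showed that, for $k\ge3$ and $c<k$, no polynomial time algorithm maps $k$-CNFs on $n$ variables to equivalent instances of $O(n^c)$ bits, unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$. A compression of $\CVP_p$ to $O(n^c)$ bits, composed with Theorem~\ref{thm:main} for some $k>\max(c,2)$, would be such an algorithm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:evenapprox}]
Let $\varepsilon=\delta/4$, and let $\varphi$ be a $k$-CNF with $m=O(n)$ clauses. Split the clauses into $g=\lceil m/T\rceil$ blocks of size at most $T$. We take $T$ to be a constant such that $(k-1)g\le\varepsilon n$ for large $n$. Apply Theorem~\ref{thm:gadget} to each block, viewed as a formula on its own at most $kT$ variables, with separate $z$ variables for each block. Let $\Phi$ and $K$ be the sums of the costs and of the thresholds. Then $\Phi$ has between $n$ and $(1+\varepsilon)n$ variables, and $K\le g(1/\xi)^{O(1)}$.

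If $\varphi$ is satisfiable, then $\min\Phi\le K+\xi g$. Suppose instead that every assignment violates at least $u$ blocks. For $x\in\Z^n$, replace its non-Boolean coordinates by $0$. On each block violated by the result, $x$ is not a satisfying Boolean assignment. Hence $\min\Phi\ge K-\xi g+u/2$.

For the first statement take $\xi=1/(8g)$ and $u=1$. The two bounds are $K+1/8$ and $K+3/8$, where $K\le n^{O(1)}$. This is a gap of $1+n^{-c}$ for a constant $c$. If $(1+n^{-c})$-$\CVP_p$ had a $2^{(1-\delta)n}$-time algorithm for every $c$, then by Theorem~\ref{thm:sparse} we could solve $k$-SAT, for every $k$, in time $2^{\varepsilon n+(1-\delta)(1+\varepsilon)n}\le2^{(1-\delta/2)n}$.

For the second statement, start from a Gap-SETH instance with gap $\eta$ and sample $m=\Theta(n/\eta)$ of its clauses. In the unsatisfiable case, the Chernoff and union bounds show that with high probability every assignment violates at least $\eta m/2$ sampled clauses. So we may take $u=\eta g/4$. With $1/\xi=\lceil32/\eta\rceil$, the two bounds differ by at least $\eta g/16$, while $K=O(g)$. This is a constant gap, and we conclude in the same way.
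\end{proof}

\section{Constant Factor Inapproximability for $p<2$}\label{sec:gap}

In this section we prove the following reduction.

\begin{theorem}\label{thm:gapred}
Fix $1\le p<2$, positive integers $k$ and $\Delta$, and $\varepsilon>0$. There are a constant $\gamma>1$ and a deterministic algorithm as follows. The input is a $k$-CNF $\varphi$ on $n$ variables, with $n$ large, in which each variable occurs in at most $\Delta$ clauses. The output is a list of $\gamma$-$\CVP_p$ instances.
\begin{description}
\item[Completeness:] If $\varphi$ is satisfiable, then some instance in the list is a YES instance.
\item[Soundness:] If $\varphi$ is unsatisfiable, then all instances in the list are NO instances.
\item[Size:] There are at most $2^{\varepsilon n}$ instances, each of rank at most $(1+\varepsilon)n$ and of size $\poly(n)$. The running time is $2^{\varepsilon n}\poly(n)$.
\end{description}
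\end{theorem}

Theorem~\ref{thm:gap} follows. If $\gamma$-$\CVP_p$ had a $2^{(1-\delta)n}$-time algorithm for every $\gamma>1$, then Theorems~\ref{thm:sparse} and~\ref{thm:gapred} with $\varepsilon=\delta/6$ would solve $k$-SAT, for every $k$, in time $2^{2\varepsilon n+(1-\delta)(1+\varepsilon)n}\le2^{(1-\delta/2)n}$.

\subsection{Notations and Definitions}

The notation in this section is independent of Section~\ref{sec:even}. Our first tool multiplies an integer by a number selected by $T$ bits.

\begin{lemma}[Selector Gadget]\label{lem:selector}
Let $1\le p<2$ and $\xi>0$, let $T,N$ be positive integers, and let $c:\{0,1\}^T\to\{0,\dots,N-1\}$. There are a $p$-cost $S(f,y,z)$ on $\Z^T\times\Z\times\Z$ and a real $K>0$ such that:
\begin{enumerate}
\item $S\le K+\xi$ if $f\in\{0,1\}^T$, $0\le y<N$ and $z=c(f)y$;
\item $S\ge K$ at every integer point, and $S\ge K+1$ unless $f\in\{0,1\}^T$ and $z=c(f)y$.
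\end{enumerate}
\end{lemma}
\begin{proof}
For $a\in\{0,1\}^T$ let $D_a(f):=\sum_{j:a_j=0}f_j+\sum_{j:a_j=1}(1-f_j)$. For Boolean $f$ this is the Hamming distance from $f$ to $a$. For an integer $\Lambda\ge2N^2$ define
\[
S:=\sum_{j\in[T]}|2f_j-1|^p+\sum_{a\in\{0,1\}^T}\Big(\big|\Lambda D_a(f)+(z-c(a)y)\big|^p+\big|\Lambda D_a(f)-(z-c(a)y)\big|^p\Big).
\]
Let $F(f):=\sum_a|D_a(f)|^p$ and $K:=T+2\Lambda^pF(0)$. The function $F$ is convex and invariant under each reflection $f_j\mapsto1-f_j$. So it is constant on $\{0,1\}^T$, and it does not increase when an integer coordinate is moved to the nearest of $0$ and $1$. Hence $F\ge F(0)$ on $\Z^T$.

By convexity, the summand for $a$ is at least $2\Lambda^p|D_a(f)|^p$. The first sum in $S$ is at least $T$, and it is at least $T+2$ if $f$ is not Boolean. If $f$ is Boolean, the summand for $a=f$ exceeds its lower bound by $2|z-c(f)y|^p$. This proves the second item.

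For the first item, the summand for $a=f$ vanishes. For $a\ne f$, put $u=\Lambda D_a(f)\ge\Lambda$ and $v=|z-c(a)y|\le N^2\le u/2$. By Taylor's theorem,
\[
(u+v)^p+(u-v)^p-2u^p\le p(p-1)v^2(u/2)^{p-2}\le2N^4(\Lambda/2)^{p-2}.
\]
Since $p<2$, this is at most $2^{-T}\xi$ when $\Lambda$ is large.
\end{proof}

Next we need two kinds of codes. We write $u*v$ for the coordinatewise product.

\begin{theorem}[\cite{GS96,SAKSD01}]\label{thm:tower}
Fix a prime $q$. For every $h\ge1$ there is a curve over $\F_{q^2}$ of genus at most $q^h$, with $\nu=(q-1)q^h$ rational points and a further rational point $P_\infty$. For $0\le u<\nu$, one can compute in time $\poly(\nu)$ a basis of the code $\mathcal C(u)\subseteq\F_{q^2}^\nu$ obtained by evaluating the Riemann--Roch space of $uP_\infty$ at these $\nu$ points.
\end{theorem}

\begin{lemma}\label{lem:codes}
Fix an integer $L\ge4$ and a prime $q>2L$. For all large $d$, one can construct in time $\poly(d)$ linear codes $\cX,\cY,\cZ\subseteq\F_{q^2}^d$ and a partition of $[d]$ into possibly empty sets $I_1,\dots,I_{2L}$ such that:
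\begin{enumerate}
\item $\cX$ has codimension at most $10d/L$;
\item for each $l$, every vector in $\F_{q^2}^{I_l}$ extends to a word of $\cY$;
\item $u*v\in\cZ$ for all $u\in\cX$ and $v\in\cY$, and every nonzero word of $\cZ$ has weight greater than $d/(2qL)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the curve of Theorem~\ref{thm:tower} with the largest $\nu\le d$, so that $\nu>d/q$. Let $g$ be its genus, and let $a:=\lfloor\nu/L\rfloor$. Then $a\ge\nu/(2L)\ge g$. Consider the codes
\[
\mathcal C(\nu-2a-2g),\qquad\mathcal C(a+2g-1),\qquad\mathcal C(\nu-a-1).
\]
By the Riemann--Roch theorem, the first has codimension at most $2a+3g\le5\nu/L$, and the second takes all values on any set of at most $a$ coordinates. A product of words from the first two codes lies in the third, which has distance greater than $a$. Partition the $\nu$ coordinates into $2L$ sets of size at most $a$.

Now take direct sums of $\lceil d/\nu\rceil\le2d/\nu$ copies of each code, and let $I_l$ be the union of the copies of the $l$-th set. Delete the surplus coordinates, shortening the first and third codes and puncturing the second.
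\end{proof}

The second kind are the expander codes of Sipser and Spielman. The parameters below come from Ramanujan graphs of degree $\beta^{-O(1)}$, with inner codes on the Gilbert--Varshamov bound, after shortening to the required length.

\begin{theorem}[\cite{SS96}]\label{thm:ldpc}
For every $0<\beta<1/2$ there are $w\le\beta^{-O(1)}$ and $\eta>0$ as follows. For all large $s$, one can construct in time $\poly(s)$ a $0/1$ matrix $H$ with $s$ columns, at most $\beta s$ rows and at most $w$ ones in each row, whose kernel over $\F_2$ has no nonzero vector of weight at most $\eta s$.
\end{theorem}

\subsection{Construction}

\paragraph{Constants.} First choose $\beta$ so small that $2\Delta^2\beta\log_2(w+1)\le\varepsilon/2$, where $w$ and $\eta$ are given by Theorem~\ref{thm:ldpc}. Next choose a large integer $L\ge4$ and put $T:=L^2$, so that
\[
T>w,\qquad 80k\Delta(\log_2T)/L\le\varepsilon/2,
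\]
and the interval $[T,T^2]$ contains $T$ distinct primes $q_1,\dots,q_T$. Let $N$ be their product. For $a\in\{0,1\}^T$, let $c(a)\in[0,N)$ satisfy $c(a)\equiv a_j\pmod{q_j}$ for all $j$.

Put $d:=\lceil\Delta n/T\rceil$ and $Q:=8kLd$. For large $n$ we have $dT\le2\Delta n$. Since $d$ and $Q$ are both $\Theta(n)$, there is a constant $\xi>0$ such that for all large $n$,
\begin{equation}\label{eq:xi}
3\xi Q\le\frac d{2T^2L}\qquad\text{and}\qquad3\xi QT\le\frac{\eta n}{T^2}.
\end{equation}
Let $S$ and $K$ be given by Lemma~\ref{lem:selector} for these $T,N,c,\xi$. Let $\cX_j,\cY_j,\cZ_j$ and $I_{j,1},\dots,I_{j,2L}$ be given by Lemma~\ref{lem:codes} for the prime $q_j$.

\paragraph{The array of clauses.} Place the at most $\Delta n$ clauses in distinct cells of an array with $d$ rows and $T$ columns. Column $j$ will be checked modulo $q_j$. For $t\in[k]$, define the affine form $f^t_{ij}$ to be $1-x_v$ if the $t$-th literal in cell $(i,j)$ is $x_v$, to be $x_v$ if that literal is $\neg x_v$, and to be $0$ if the cell is empty. Let $V_j$ be the set of variables that occur in column $j$.

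For $j<j'$, take the matrix of Theorem~\ref{thm:ldpc} with $s_{jj'}:=|V_j\cap V_{j'}|+\lceil n/T^2\rceil$ columns. Let $H_{jj'}$ consist of its first $|V_j\cap V_{j'}|$ columns, indexed by the variables in $V_j\cap V_{j'}$.

\paragraph{Variables and cost.} A \emph{channel} is a triple $\lambda=(t,l,b)\in[k]\times[2L]\times\{0,1\}$. The variables are $x\in\Z^n$ and, for each channel $\lambda$ and row $i$, two vectors $y^\lambda_i,z^\lambda_i\in\Z^2$. The cost is a sum of $Q$ selectors:
\[
\Phi:=\sum_{\lambda=(t,l,b)}\ \sum_{i\in[d]}\ \sum_{e\in\{1,2\}}S\big((f^t_{i1},\dots,f^t_{iT}),\,y^\lambda_{i,e},\,z^\lambda_{i,e}\big).
\]
For each $j$, fix an $\F_{q_j}$-linear identification of $\F_{q_j}^2$ with $\F_{q_j^2}$. Reducing modulo $q_j$ then turns $y^\lambda$, $z^\lambda$ and $(f^t_{ij})_{i\in[d]}$ into words of $\F_{q_j^2}^d$. We denote these words by $y^\lambda[j]$, $z^\lambda[j]$ and $f^t[j]$.

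\paragraph{Guesses and constraints.} A \emph{guess} consists of a coset $\sigma^t_j+\cX_j$, with a fixed representative $\sigma^t_j$, for each $t$ and $j$, and of a vector $h_{jj'}$ for each $j<j'$. The vector $h_{jj'}$ has one entry from $\{0,\dots,w\}$ for each row of $H_{jj'}$. Given a guess, we impose the following constraints.
\begin{description}
\item[Type 1:] For each $j$ and each channel $\lambda=(t,l,b)$,
\[
f^t[j]-\sigma^t_j\in\cX_j,\qquad y^\lambda[j]\in\cY_j,\qquad z^\lambda[j]-\sigma^t_j*y^\lambda[j]\in\cZ_j .
\]
\item[Type 2:] For all $j,l,t$ and all $i\in I_{j,l}$,
\[
y^{(t,l,0)}[j]_i=f^t[j]_i-1,\qquad z^{(t,l,0)}[j]_i=0 .
\]
\item[Type 3:] For all $j,l$ and all $i\in I_{j,l}$,
\[
y^{(1,l,1)}[j]_i=1,\qquad y^{(t+1,l,1)}[j]_i=z^{(t,l,1)}[j]_i\quad(1\le t<k),\qquad z^{(k,l,1)}[j]_i=0 .
\]
\item[Type 4:] For all $j<j'$, the equation $H_{jj'}\,x|_{V_j\cap V_{j'}}=h_{jj'}$ holds over $\Z$.
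\end{description}
Type 1 forces all multiplications to be exact once most of them are. Types 2 and 3 then say that, modulo $q_j$, the vector $x$ is a Boolean assignment satisfying column $j$. Type 4 makes the assignments for different primes agree.

All the constraints are linear equations or congruences in the integer variables. For each guess whose constraints have a solution, we output the lattice and target that Fact~\ref{fact:cost} gives for $\Phi$ under these constraints. The radius is a rational $\rho$ with $Q(K+\xi)\le\rho^p\le Q(K+2\xi)$. The approximation factor is
\[
\gamma:=\left(\frac{K+3\xi}{K+2\xi}\right)^{1/p}>1 .
\]

\subsection{Analysis}

\paragraph{Parameters of the reduction.} The constants $K$ and $\xi$, and hence $\gamma$, do not depend on $n$. The rank is $n+2Q\le n+32k\Delta n/L\le(1+\varepsilon)n$. The number of choices for the cosets is at most
\[
\left(T^4\right)^{kT\cdot10d/L}\le2^{80k\Delta n(\log_2T)/L}\le2^{\varepsilon n/2}.
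\]
Each variable lies in at most $\Delta$ of the sets $V_j$, so $\sum_{j<j'}s_{jj'}\le2\Delta^2n$ for large $n$. The number of choices for the vectors $h_{jj'}$ is therefore at most $(w+1)^{2\Delta^2\beta n}\le2^{\varepsilon n/2}$. Each instance is built in polynomial time.

\paragraph{Completeness.} Let $x\in\{0,1\}^n$ satisfy $\varphi$. Consider the guess formed by the cosets of the words $f^t[j]$ and by the vectors $H_{jj'}\,x|_{V_j\cap V_{j'}}$. Type 4 holds for this guess.

For each $j$ and each channel $\lambda=(t,l,b)$, Lemma~\ref{lem:codes} provides a word of $\cY_j$ whose entry at each $i\in I_{j,l}$ is $f^t_{ij}-1$ if $b=0$, and is $\prod_{t'<t}f^{t'}_{ij}$ if $b=1$. By the Chinese Remainder Theorem, we can choose $y^\lambda_i\in\{0,\dots,N-1\}^2$ so that $y^\lambda[j]$ is this word for every $j$. Put $z^\lambda_i:=c(f^t_{i1},\dots,f^t_{iT})\,y^\lambda_i$.

Then $z^\lambda[j]=f^t[j]*y^\lambda[j]$. Type 1 holds because $(f^t[j]-\sigma^t_j)*y^\lambda[j]\in\cZ_j$. Type 2 holds because $x$ is Boolean, and Type 3 holds because $\prod_tf^t_{ij}=0$ in every cell. By Lemma~\ref{lem:selector}, $\Phi\le Q(K+\xi)\le\rho^p$.

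\paragraph{Soundness.} Suppose that some instance in the list is not a NO instance. Then, for some guess, an integer point satisfies all the constraints and has $\Phi\le(\gamma\rho)^p\le Q(K+3\xi)$. We show that $\varphi$ is satisfiable.

Call a selector $S(f,y,z)$ \emph{faulty} unless $f$ is Boolean and $z=c(f)y$. By Lemma~\ref{lem:selector}, at most $3\xi Q$ selectors are faulty.

\begin{claim}\label{claim:exact}
For every $j$ and every channel $\lambda=(t,l,b)$, we have $z^\lambda[j]=f^t[j]*y^\lambda[j]$.
\end{claim}
\begin{proof}
The difference of the two sides is
\[
\left(z^\lambda[j]-\sigma^t_j*y^\lambda[j]\right)-\left(f^t[j]-\sigma^t_j\right)*y^\lambda[j].
\]
It lies in $\cZ_j$, by Type 1 and Lemma~\ref{lem:codes}. Since $c(a)\equiv a_j\pmod{q_j}$, it vanishes in every row where neither selector of $\lambda$ is faulty. By \eqref{eq:xi}, its weight is at most $d/(2q_jL)$. So it is zero.
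\end{proof}

Fix $j$. By Claim~\ref{claim:exact} and Type 2, $f^t_{ij}(f^t_{ij}-1)\equiv0\pmod{q_j}$ for all $i$ and $t$. Hence there is a vector $x^{(j)}\in\{0,1\}^{V_j}$ that is congruent to $x|_{V_j}$ modulo $q_j$. By Claim~\ref{claim:exact} and Type 3, $\prod_tf^t_{ij}\equiv0\pmod{q_j}$ for all $i$. So $x^{(j)}$ satisfies every clause in column $j$.

\begin{claim}\label{claim:agree}
For all $j<j'$, the assignments $x^{(j)}$ and $x^{(j')}$ agree on $V_j\cap V_{j'}$.
\end{claim}
\begin{proof}
Let $u$ and $u'$ be their restrictions to $V_j\cap V_{j'}$. By Type 4, $H_{jj'}u\equiv h_{jj'}\pmod{q_j}$. Both sides have entries in $\{0,\dots,w\}$, and $w<q_j$, so they are equal. In the same way, $H_{jj'}u'=h_{jj'}$. Thus $H_{jj'}(u-u')=0$ over $\Z$, and hence over $\F_2$.

The vectors $u$ and $u'$ can differ only at variables $v$ with $x_v\notin\{0,1\}$. Each such variable appears in a faulty selector, and a selector involves at most $T$ of the variables $x_v$. By \eqref{eq:xi}, $u-u'$ has weight at most $\eta n/T^2\le\eta s_{jj'}$. Theorem~\ref{thm:ldpc} gives $u\equiv u'\pmod2$, and so $u=u'$.
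\end{proof}

By Claim~\ref{claim:agree}, the assignments $x^{(1)},\dots,x^{(T)}$ have a common extension, and this extension satisfies $\varphi$. This proves Theorem~\ref{thm:gapred}.

\section{Open Problems}\label{sec:open}

The central remaining question is the SETH-hardness of $\CVP_2$. Our squaring gadget uses terms of degree three and four, which a sum of squares does not have. The barrier of \cite{AK23} applies to $p=2$ without any promise, although only to polynomial time reductions. We mention two further questions.

\paragraph{Constant factors for $p>2$.} Does Theorem~\ref{thm:gap} hold for $2<p<\infty$? The assumption $p<2$ enters our proof only through Lemma~\ref{lem:selector}.

\paragraph{The Shortest Vector Problem.} Does SETH imply a $2^{cn}$ lower bound, with an explicit $c>0$, for finding a shortest nonzero lattice vector in an even norm? Our auxiliary variables create many very short lattice vectors, so our instances do not seem to be a suitable starting point.

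\end{document}
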